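\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\rlie}{\mathring{\mathcal{L}}}
\newcommand{\gbar}{\bar g}
\newcommand{\gtil}{\tilde g}
\newcommand{\nhat}{\widehat\nabla}
\newcommand{\Rhat}{\widehat R}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Initial data sets with vanishing Bartnik mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

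\begin{abstract}
The Bartnik mass of a compact initial data set is the infimum of the masses of its horizon-free extensions satisfying the dominant energy condition. It has been conjectured to be positive unless the data come from Minkowski spacetime. We settle this question in three space dimensions. We prove that every sufficiently small ball in a slice of a pp-wave spacetime satisfying the dominant energy condition has zero Bartnik mass, so that the conjecture fails, even in vacuum. Conversely, with Bray's outer-minimizing condition on the extensions, we prove that a domain of zero Bartnik mass is locally a slice of a pp-wave. Both proofs use the perturbation method behind the density theorems for initial data sets.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{initial data set} $(M,g,K)$ is an oriented Riemannian $3$-manifold with a symmetric $2$-tensor $K$. All data in this paper are smooth. The energy and momentum densities are given by the constraint equations
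\[
2\mu=\scal^g+(\tr^gK)^2-|K|_g^2,\qquad J=\divg^gK-d(\tr^gK),
\]
and the \emph{dominant energy condition} is the inequality $\mu\geq|J|_g$. If such data are asymptotically Euclidean, then their ADM energy and linear momentum satisfy $E\geq|P|$ by the positive mass theorem \cite{SY,Witten,EHLS}, and their \emph{mass} is $m=(E^2-|P|^2)^{1/2}$.

Bartnik \cite{B89,B97} proposed to localize this quantity. Let $(\Omega,g,K)$ be a compact connected initial data set with smooth boundary. An \emph{extension} of $\Omega$ is an asymptotically Euclidean initial data set which contains $\Omega$ and satisfies the dominant energy condition. Some further requirement is needed to prevent $\Omega$ from being hidden behind a small horizon. Following Bray \cite{Bray}, we call an extension \emph{admissible} if $\partial\Omega$ is outer-minimizing in it. Other choices are discussed in Remark~\ref{remHorizons}. The \emph{Bartnik mass} of $\Omega$ is
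\[
m_B(\Omega)=\inf\{m(M,g,K):(M,g,K)\text{ is an admissible extension of }\Omega\}.
\]
Clearly $m_B\geq0$. Bartnik's \emph{strict positivity conjecture} asserts that $m_B(\Omega)>0$ unless $\Omega$ comes from Minkowski spacetime.

When $\Omega$ and all competing extensions have $K=0$, Huisken and Ilmanen \cite{HI} proved that the mass is positive unless $\Omega$ is locally flat. Anderson and Jauregui \cite{AJ} showed that only such a local conclusion can be expected. For general $K$ the conjecture involves the \emph{pp-wave spacetimes}, whose metrics have the local form
\begin{equation}\label{eqPP}
\gamma=2\,du\,dv+\Psi(u,y)\,du^2+|dy|^2,\qquad y\in\bR^2.
\end{equation}
In high dimensions their analogues have asymptotically Euclidean slices with $E=|P|$, and Huang and Lee \cite{HL} used these to give counterexamples in dimensions $n\geq9$. This mechanism is not available in dimension three, where $E=|P|$ holds only for slices of Minkowski spacetime, see Beig and Chru\'sciel \cite{BC} and Hirsch and Zhang \cite{HZ}. Much is known about extensions which attain the infimum \cite{HL,HH}, but such extensions need not exist. Positivity for domains associated with black holes is studied in the recent preprint \cite{AKMS}. To our knowledge, the conjecture has remained open in the physical dimension.

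The purpose of this paper is to settle it. We say that an initial data set is \emph{contained in a pp-wave} if it can be embedded isometrically, with second fundamental form $K$, in a spacetime of the form \eqref{eqPP}. This includes Minkowski spacetime.

\begin{theorem}\label{thMain}
Let $(\Omega,g,K)$ be a compact connected three-dimensional initial data set with smooth boundary which satisfies the dominant energy condition.
\begin{enumerate}[(i)]
\item If an interior point $p$ has a neighborhood contained in a pp-wave, then every sufficiently small closed geodesic ball centered at $p$ has zero Bartnik mass.
\item If $m_B(\Omega)=0$, then every interior point of $\Omega$ has a neighborhood contained in a pp-wave.
\end{enumerate}
\end{theorem}

Thus the small balls around $p$ have zero Bartnik mass if and only if the data near $p$ are contained in a pp-wave. For example, part (i) applies at the origin to
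\[
g=(1+y_1^2-y_2^2)\,du^2+|dy|^2,\qquad K=-|\nabla u|^{-1}\nabla^2u.
\]
These data are vacuum. They do not come from Minkowski spacetime, since at the origin $K$ vanishes and the curvature of $g$ does not. Hence the strict positivity conjecture is false. On the other hand, part (ii) shows that $m_B(\Omega)>0$ if $\mu>|J|_g$ at one point, or if $\Omega$ is a spacelike domain in a Kerr spacetime of nonzero mass.

Our method comes from the density theorem of Dahl and Sakovich \cite{DS}, which builds on Corvino and Schoen \cite{CS} and on Eichmair, Huang, Lee, and Schoen \cite{EHLS}. It has two parts. The first is to cut off the data far out and to restore the energy condition by a conformal factor and the conformal Killing operator, while keeping track of the mass. We apply this to a pp-wave, which decays too slowly to have a mass, and find that the approximating data have $E-|P|\to0$. Physically this reverses the limit of Aichelburg and Sexl \cite{AS}. The second part is to make the energy condition strict, using the absence of a cokernel for the linearized constraints. We use a one-directional version of this to complete the proof of (ii). That proof also relies on the Jang equation \cite{SY} and on an isoperimetric argument of Dong and Song \cite{DongSong}, which was applied to Jang graphs by Allen, Bryden, Kazaras, and Khuri \cite{ABKK}.

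Section~\ref{secPrelim} contains definitions and a characterization of slices of pp-waves. Part (i) is proven in Section~\ref{secWaves}. In Section~\ref{secRest} we replace an extension of small mass by one of small energy. In Section~\ref{secJang} we deduce that a domain of zero mass carries a parallel causal line field, and in Section~\ref{secStrict} we finish the proof of (ii). Section~\ref{secRemarks} contains some comments.

\section{Preliminaries}\label{secPrelim}

\subsection{Asymptotically Euclidean initial data}

On $\bR^3$ we write $r=(1+|x|^2)^{1/2}$, and $B_R$ is the ball $\{|x|<R\}$. The symbol $O_\infty(r^{-a})$ means that derivatives of each order $i$ are $O(r^{-a-i})$.

\begin{definition}
An initial data set is \emph{asymptotically Euclidean} if it is connected, complete, without boundary, and diffeomorphic outside a compact set to the exterior of a ball in $\bR^3$, where
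\[
g-\delta\in C^{2,\alpha}_{-\tau},\qquad K\in C^{1,\alpha}_{-1-\tau},\qquad(\mu,J)\in C^{0,\alpha}_{-3-\tau_0}
\]
for some $0<\alpha<1$, $\frac12<\tau<1$ and $\tau_0>0$. The subscripts give the rates of decay.
\end{definition}

The energy and linear momentum are the limits of the integrals of $\frac1{16\pi}(\partial_ig_{ij}-\partial_jg_{ii})n^j$ and $\frac1{8\pi}(K-(\tr K)g)_{ij}n^j$ over large spheres. We let $\cA(\Omega,g)$ be the infimum of the perimeters of the bounded sets containing $\Omega$. Thus $\partial\Omega$ is outer-minimizing if its area equals $\cA(\Omega,g)$.

The densities of the data $(\hat g,\hat K)=(\psi^4g,\psi^2K)$ are $\hat\mu=\psi^{-4}(\mu-4\psi^{-1}\Delta\psi)$ and $\hat J=\psi^{-2}(J+4\psi^{-1}K(\nabla\psi,\cdot))$. Hence
\begin{equation}\label{eqConf}
\psi^5(\hat\mu-|\hat J|_{\hat g})\geq\psi(\mu-|J|_g)-4\Delta\psi-4|K||\nabla\psi|.
\end{equation}
If $\psi\to1$ at infinity, then this change preserves $P$ and adds $-\frac1{2\pi}\int\Delta\psi$ to $E$. The following is a variant of \cite[Lemma~1]{SY}.

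\begin{lemma}\label{lemStrict}
Let $(M,g,K)$ be asymptotically Euclidean with $\mu\geq|J|$. There is a positive function $\varphi$ tending to zero at infinity such that for $\psi=1+\eta\varphi$, $\eta>0$, the data $(\psi^4g,\psi^2K)$ are asymptotically Euclidean, satisfy $\hat\mu>|\hat J|$, and have energy $E+c\eta$ with $c>0$.
\end{lemma}

\begin{proof}
Choose a positive function $\vartheta\geq|K|^2$ which is a multiple of $r^{-2-2\tau}$ near infinity, or of $r^{-4}$ if $K=O(r^{-2})$. Let $\varphi_0>0$ be the decaying solution of $-\Delta\varphi_0=\vartheta$, and set $\varphi=1-e^{-\varphi_0}$. Then $-\Delta\varphi=e^{-\varphi_0}(\vartheta+|\nabla\varphi_0|^2)>|K||\nabla\varphi|$, and we apply \eqref{eqConf}.
\end{proof}

\subsection{Initial data in pp-wave spacetimes}

Our convention is $K(Y,Z)=\gamma(\nabla_Yn,Z)$, where $n$ is the future unit normal. A spacelike hypersurface of \eqref{eqPP} is locally a graph $v=F(u,y)$. Suppose that the parallel null field $\partial_v$ is future directed. Then $\partial_v=|\nabla u|\,n+\nabla u$ along the graph, and the induced data are
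\begin{equation}\label{eqPPdata}
g=S\,du^2+|dy+\nabla_yF\,du|^2,\qquad K=-|\nabla u|^{-1}\nabla^2u,
\end{equation}
where $S=\Psi+2\partial_uF-|\nabla_yF|^2=|\nabla u|^{-2}$. Since $\ric^\gamma=-\frac12\Delta_y\Psi\,du^2$, we have
\begin{equation}\label{eqPPsources}
\mu=-\frac{\Delta_y\Psi}{2S},\qquad J=-\mu\nu^\flat,\qquad\text{where }\nu=\frac{\nabla u}{|\nabla u|}.
\end{equation}

For any initial data set, the bundle $\bR\oplus TM$ has the Lorentzian metric $-a^2+|Z|^2$ and the metric connection
\[
\nhat_Y(a,Z)=\big(Ya+K(Y,Z),\ \nabla_YZ+aK(Y,\cdot)^\sharp\big).
\]
Its curvature $\Rhat$ is given by the Gauss and Codazzi equations. If $\Rhat=0$, then the data are locally contained in Minkowski spacetime.

\begin{definition}
A \emph{parallel direction} is a vector field $w$ with $|w|\leq1$ such that
\begin{equation}\label{eqParallel}
\nabla_iw_j=-K_{ij}+\omega_iw_j,\qquad\text{where }\omega=K(\cdot,w).
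\end{equation}
\end{definition}

Equation \eqref{eqParallel} says that $\nhat(1,w)=\omega\otimes(1,w)$. It implies that
\begin{equation}\label{eqDomega}
\Rhat(Y,Z)(1,w)=d\omega(Y,Z)\,(1,w),\qquad d(1-|w|^2)=2(1-|w|^2)\,\omega.
\end{equation}
In particular, on a connected manifold either $|w|<1$ everywhere or $|w|=1$ everywhere.

\begin{lemma}\label{lemPP}
Suppose that $\mu\geq|J|$, and that $\nu$ is a parallel direction of unit length with $\mu+J(\nu)=0$ and $d\omega=0$. Then the data are locally contained in a pp-wave.
\end{lemma}

\begin{proof}
Locally there is $N>0$ with $dN=-N\omega$. Then $\nabla(N\nu)=-NK$ is symmetric, so $N\nu=\nabla u$ for a function $u$. The Lorentzian metric $\gamma=g+2\,du\,dv$ has the parallel null field $\partial_v$, and it induces $(g,K)$ on $\{v=0\}$, where $\partial_v=N(n+\nu)$. We have $\ric^\gamma(\partial_v,\cdot)=0$, and $\scal^\gamma$ is the scalar curvature of the level surfaces of $u$ in $\{v=0\}$. Evaluating the Einstein tensor on $(\partial_v,n)$ gives $\scal^\gamma=2(\mu+J(\nu))=0$. Hence these surfaces are flat, and in suitable coordinates
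\[
\gamma=2\,du\,dv+\Psi\,du^2+2Y_a\,du\,dy^a+|dy|^2.
\]
The hypotheses give $J=-\mu\nu^\flat$. Thus $0=J(\partial_a)=-N\ric^\gamma(\partial_u,\partial_a)$, while $\ric^\gamma(\partial_u,\partial_a)=\frac12\partial_b(\partial_aY_b-\partial_bY_a)$. So the curl of $Y$ depends on $u$ only, and we remove it by rotating $y$ through an angle depending on $u$. Then $Y=\nabla_yF$, and replacing $v$ by $v+F$ gives \eqref{eqPP}.
\end{proof}

\section{Perturbation of a pp-wave to asymptotically Euclidean initial data}\label{secWaves}

In this section we prove a more precise form of Theorem~\ref{thMain}(i).

\begin{theorem}\label{thWaves}
Suppose that a neighborhood of $p$ satisfies the dominant energy condition and is contained in a pp-wave. Then every sufficiently small closed geodesic ball centered at $p$ has admissible extensions of arbitrarily small mass. These are diffeomorphic to $\bR^3$, and every closed immersed surface $\Gamma$ in them has a point where its mean curvature satisfies $|H_\Gamma|>|\tr_\Gamma K|$.
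\end{theorem}

The idea is as follows. We extend the wave to a beam of null matter on $\bR^3$, for which $\Psi$ behaves like $-\log|y|$. Cutting off the logarithm at a large radius $R$ gives data which are Euclidean near infinity, but creates a ring of negative energy. We cancel the ring by the construction of \cite[Lemma~4.2]{DS}. Since the matter in the ring is null, this adds the same amount to $E$ and to $|P|$, up to errors which vanish as $R\to\infty$.

We begin with a normalization. The form \eqref{eqPP} is preserved by translations, by null rotations fixing $\partial_v$, and by the maps $(u,v)\mapsto(cu,v/c)$ and $v\mapsto v+cu$. We may therefore assume that the data near $p$ are given by \eqref{eqPPdata} for functions $\Psi_0,F_0$ of $x=(u,y)$, with $p=0$, $\Psi_0(0)=1$, $F_0(0)=0$ and $dF_0(0)=0$. We rescale the geodesic ball of radius $s$ to a ball $\Omega$ of radius one. This replaces $\Psi_0,F_0$ by $\Psi_0(sx)$ and $s^{-1}F_0(sx)$, which converge smoothly to $1$ and $0$ as $s\to0$. In particular $\Omega\subset B_{5/4}$ for small $s$.

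Write $\rho=|y|$. Let $\chi_1(u)\in[0,1]$ equal $1$ for $|u|\leq2$ and $0$ for $|u|\geq3$, and let $\chi_2(y)$ equal $1$ for $\rho\leq3$ and $0$ for $\rho\geq4$. Set
\[
\Psi_1=\chi_1\chi_2\,(\Psi_0(sx)-1),\qquad F_1=\chi_1\chi_2\,s^{-1}F_0(sx).
\]
Fix an even function $a(u)\geq0$ which equals $1$ on $[-3,3]$ and is supported in $[-4,4]$, and let $A$ be its odd primitive. Fix a nondecreasing function $b$ with $b=0$ on $[0,2]$, $b'>0$ on $[3,4]$ and $b=1$ on $[5,\infty)$. Fix a nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $R\geq10$ and $\varepsilon>0$ define
\begin{gather*}
\lambda_R(t)=-\int_0^tb(t')\chi(t'/R)\,\frac{dt'}{t'},\\
\Psi=1+\Psi_1+\varepsilon a(u)\lambda_R(\rho),\qquad F=F_1-\tfrac\varepsilon2A(u)\lambda_R(|x|).
\end{gather*}
Let $(g,K)$ be the data \eqref{eqPPdata} on $\bR^3$ defined by $\Psi$ and $F$. Below, $\varepsilon$ is a small absolute constant, and $s$ is any number which is small enough in terms of $\varepsilon$. Constants $C$ do not depend on the parameters, and $o(1)$ refers to $R\to\infty$ with all other parameters fixed. We put $E_0=\frac\varepsilon8\int a\,du$.

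\begin{lemma}\label{lemCut}
The data $(g,K)$ have the following properties.
\begin{enumerate}[(a)]
\item They equal the rescaled original data on $B_2$, are independent of $R$ on $B_R$, and equal $(\delta,0)$ outside $B_{3R}$.
\item We have $\mu=\mu_b+\mu_r$ with $\mu_b\geq0$. The function $\mu_r$ is supported in the ring $\{|u|\leq4,\ R\leq\rho\leq2R\}$, and satisfies $|\mu_r|\leq CR^{-2}$ and $\int\mu_r=-8\pi E_0+o(1)$.
\item We have $|g-\delta|+|\partial g|\leq C\varepsilon r^{-1}$ and $|K|\leq C\varepsilon r^{-2}$. In the orthonormal frame $(\nu,\partial_{y^1},\partial_{y^2})$, the connection coefficients and their first derivatives are bounded by $C\varepsilon r^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute
\[
S=1+\Psi_1+2\partial_uF_1+\varepsilon a\big(\lambda_R(\rho)-\lambda_R(|x|)\big)-\varepsilon A\lambda_R'(|x|)\frac u{|x|}-|\nabla_yF|^2,
\]
and (a) follows. Next, $\Delta_y\lambda_R(\rho)=-b'(\rho)/\rho-\chi'(\rho/R)/(R\rho)$. The second term gives $\mu_r=\varepsilon a\chi'(\rho/R)/(2SR\rho)$ in \eqref{eqPPsources}, and $\int\mu_rS\,dx=-8\pi E_0$. The remaining part of $\Delta_y\Psi$ is $\Delta_y\Psi_1-\varepsilon ab'/\rho$. It is nonpositive for $\rho\leq3$ by the dominant energy condition, for $3\leq\rho\leq4$ since $s$ is small, and trivially for $\rho\geq4$.

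For (c), note that $\lambda_R^{(i)}(t)=O(t^{-i})$ for $i\geq1$, uniformly in $R$. On the slab $|u|\leq4$, the functions $\lambda_R(\rho)-\lambda_R(|x|)$ and $A\lambda_R'(|x|)u/|x|$ are $O(r^{-2})$ together with all derivatives. Outside the slab $a=0$ and $A$ is locally constant. Therefore
\begin{gather*}
|S-1|+|\nabla_yF|+|\partial\nabla_yF|\leq C\varepsilon r^{-1},\\
|\partial S|+|\partial^2S|+|\nabla_y^2F|+|\partial\nabla_y^2F|\leq C\varepsilon r^{-2}.
\end{gather*}
The dual coframe is $\theta^0=S^{1/2}du$, $\theta^a=dy^a+\partial_aF\,du$, and
\[
d\theta^0=\tfrac12\partial_a(\log S)\,\theta^a\wedge\theta^0,\qquad d\theta^a=S^{-1/2}\partial_a\partial_bF\,\theta^b\wedge\theta^0.
\]
Since $K=\frac12d\log S\otimes\theta^0-\nabla\theta^0$, this proves (c), and completes the proof of (b).
\end{proof}

We use the weighted norms
\[
\|\varphi\|_X=\sum_{i\leq2}\|r^{i-5/8}\partial^i\varphi\|_{L^4},\qquad\|\vartheta\|_{X'}=\|r^{11/8}\vartheta\|_{L^4}.
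\]
By the Sobolev inequality $|\varphi|+r|\partial\varphi|\leq Cr^{-1/8}\|\varphi\|_X$. Let $\rlie_Yg$ be the trace-free part of the Lie derivative. For the Euclidean metric, the Laplacian and the vector Laplacian $Y\mapsto\divg\rlie_Y\delta$ are isomorphisms $X\to X'$, see \cite{B86,LM}. We represent vector fields by their components in the above frame. By Lemma~\ref{lemCut}(c), the corresponding operators of $g$ then differ from the Euclidean ones by at most $C\varepsilon$ in operator norm. Hence they are isomorphisms with uniformly bounded inverses.

\begin{lemma}\label{lemMomentum}
There is a vector field $Y$ with $\|Y\|_X=o(1)$ such that $\sigma=\rlie_Yg$ satisfies $\divg\sigma=\mu_r\nu^\flat$, $\sigma=O_\infty(r^{-2})$, $\|\sigma\|_{L^2}=o(1)$, and
\begin{equation}\label{eqFlux}
\lim_{t\to\infty}\int_{\partial B_t}\sigma(\partial_u,n)=-8\pi E_0+o(1).
\end{equation}
\end{lemma}

\begin{proof}
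The ring has volume at most $CR^2$, so $\|\mu_r\|_{X'}\leq CR^{-1/8}$ and $\|\mu_r\|_{L^{6/5}}\leq CR^{-1/3}$. The first bound gives $Y$. Outside $B_{3R}$ it solves the homogeneous Euclidean system, so $Y=O_\infty(r^{-1})$. The Euclidean inequality $\|\partial Y\|_{L^2}\leq\|\rlie_Y\delta\|_{L^2}$, together with Lemma~\ref{lemCut}(c) and Hardy's inequality, gives $\|Y\|_{L^6}\leq C\|\partial Y\|_{L^2}\leq C\|\sigma\|_{L^2}$. Integrating by parts we find $\|\sigma\|_{L^2}^2\leq C\|\mu_r\|_{L^{6/5}}\|Y\|_{L^6}$, so $\|\sigma\|_{L^2}=o(1)$. Finally, $\nabla u=\partial_u$ near infinity, and by \eqref{eqPPdata}
\[
\divg\big(\sigma(\nabla u,\cdot)\big)=|\nabla u|\,(\mu_r-\langle\sigma,K\rangle).
\]
Since $\|K\|_{L^2}\leq C$, integration gives \eqref{eqFlux}.
\end{proof}

Let $L>2$ be a constant to be chosen, and let $R>4L$. Set
\[
\sigma'=\rlie_{(1-\chi(|x|/2L))Y}\,g,\qquad K'=K+\sigma'.
\]
Then $\sigma'=0$ on $B_{2L}$ and $\sigma'=\sigma$ outside $B_{4L}$. By interior elliptic estimates $Y\to0$ smoothly on $B_{5L}$ as $R\to\infty$. As $\sigma'$ is trace-free, the densities of $(g,K')$ are
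\[
\mu'=\mu_b+\mu_r-\langle K,\sigma'\rangle-\tfrac12|\sigma'|^2,\qquad J'=-\mu_b\nu^\flat+e,
\]
where $e$ is supported in $\overline B_{4L}\setminus B_{2L}$ and $\sup|e|=o(1)$. Fix a function $\zeta\geq0$ which equals $1$ on this annulus and is supported in $B_{5L}\setminus\overline B_L$. The smooth function
\[
\vartheta=-\mu_r+\langle K,\sigma'\rangle+\tfrac12|\sigma'|^2+\zeta\sup|e|
\]
vanishes on $B_L$ and satisfies $\vartheta\geq|J'|-\mu'$. From $|\sigma'|\leq o(1)r^{-9/8}$ and $\|\sigma'\|_{L^2}=o(1)$ we get
\begin{equation}\label{eqTheta}
\|\vartheta\|_{X'}+\|\vartheta\|_{L^{6/5}}+\|\vartheta+\mu_r\|_{L^1}=o(1),\qquad r|K'|\leq C\varepsilon+o(1).
\end{equation}

\begin{lemma}\label{lemFactor}
There are constants $c_0,C_0>0$, independent of $L$, such that for $0<\eta<\varepsilon$ and all large $R$ the equation
\begin{equation}\label{eqFactor}
-4\Delta\varphi=(1+\varphi)\vartheta+4\big(|K'|^2|\nabla\varphi|^2+\eta^2r^{-8}\big)^{1/2}
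\end{equation}
has a smooth solution $\varphi=O_\infty(r^{-1})$ with
\begin{gather*}
|\varphi|+r|\partial\varphi|\leq C_0\eta r^{-1/8},\qquad\varphi\geq c_0\eta\ \text{ on }B_2,\\
-\frac1{2\pi}\int\Delta\varphi\leq E_0+C_0\eta.
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eqTheta}, the right hand side is a Lipschitz map $X\to X'$ with constant $C\varepsilon+o(1)$. The contraction principle gives a solution with $\|\varphi\|_X\leq C\eta+o(1)$, and it is smooth by elliptic regularity. Near infinity $g=\delta$ and the right hand side is $O(r^{-25/8})$. Hence $\varphi=O(r^{-1})$, and bootstrapping gives $\varphi=O_\infty(r^{-1})$.

Let $\varphi_0\in X$ solve $-\Delta\varphi_0=r^{-4}$. It is within $C\varepsilon$ of the Euclidean solution, so $\varphi_0\geq2c_0>0$ on $B_2$. The maximum principle and \eqref{eqTheta} give $\varphi\geq\eta\varphi_0-o(1)$.

Multiplying \eqref{eqFactor} by $\varphi$ and using the inequalities of Sobolev and Hardy, we find
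\[
\|\nabla\varphi\|_{L^2}^2\leq C(\|\vartheta\|_{L^{6/5}}+\eta)\|\nabla\varphi\|_{L^2}+C\varepsilon\|\nabla\varphi\|_{L^2}^2.
\]
Thus $\|\nabla\varphi\|_{L^2}\leq C\eta$ for large $R$. The integral of the last term of \eqref{eqFactor} is therefore at most $C\eta$, while $\int(1+\varphi)\vartheta=8\pi E_0+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thWaves}]
Choose $L$ so that $C_0L^{-1/8}<c_0/2$. Let $G$ be a smooth concave nondecreasing function with $G(t)=t$ for $t\leq c_0\eta/2$ which is constant for $t\geq c_0\eta$. Set $\psi=1+G(\varphi)$. Then $\psi=1+\varphi$ outside $B_L$, and $\psi$ equals a constant $\psi_0\geq1$ on $B_2$.

The data $(\psi^4g,\psi^2K')$ satisfy the dominant energy condition. Outside $B_L$ this follows from \eqref{eqConf} and \eqref{eqFactor}. In $B_L$ we have $\vartheta=0$ and $\mu'\geq|J'|$, and
\[
-\Delta\psi\geq-G'(\varphi)\Delta\varphi\geq G'(\varphi)|K'||\nabla\varphi|=|K'||\nabla\psi|.
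\]
These data are asymptotically Euclidean, with densities $O_\infty(r^{-4})$. By Lemma~\ref{lemFactor} their energy is at most $E_0+C_0\eta$, and by \eqref{eqFlux} their momentum has length at least $E_0-o(1)$. Hence $m^2\leq C\eta$ for large $R$. The rescaled data
\[
\hat g=(\psi/\psi_0)^4g,\qquad\hat K=(\psi/\psi_0)^2K'
\]
agree with $(g,K)$ on $B_2$. They form an extension of $\Omega$ of mass at most $C\sqrt\eta$.

Finally, $|\hat g-\delta|+r|\partial\hat g|+r|\hat K|\leq C\varepsilon$. So every sphere $\partial B_t$ has mean curvature at least $(2-C\varepsilon)/t$, which exceeds $|\tr_{\partial B_t}\hat K|$. Comparison at a point of $\Gamma$ farthest from the origin gives the last claim of the theorem. For small $s$, the distance from $p$ is $C^2$-close to $|x|$ on $B_2\setminus B_{1/2}$. Interpolating between these two functions gives a foliation of the exterior of $\Omega$ by surfaces of positive mean curvature, starting at $\partial\Omega$. The divergence theorem, applied to its unit normal, shows that $\partial\Omega$ is outer-minimizing.
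\end{proof}

\section{Perturbation to vanishing linear momentum}\label{secRest}

The Jang equation controls the energy rather than the mass. We therefore need the following result.

\begin{theorem}\label{thRest}
Let $(M,g,K)$ be an extension of $\Omega$ of mass $m$. For every $\varepsilon>0$ and every integer $l$ there are asymptotically Euclidean data $(M,g',K')$ with $\mu'>|J'|$ such that
\[
\|(g'-g,K'-K)\|_{C^l(\Omega)}<\varepsilon,\qquad0<E'<m+\varepsilon,\qquad\cA(\Omega,g')>\cA(\Omega,g)-\varepsilon,
\]
and such that, outside a compact set,
\begin{equation}\label{eqAsymp}
g'-\delta=O_\infty(r^{-1}),\quad K'=O_\infty(r^{-2}),\quad\tr K'=0,\quad\scal^{g'}=O_\infty(r^{-4}).
\end{equation}
\end{theorem}

\begin{proof}
By Lemma~\ref{lemStrict} we may assume that $E>|P|$. By \cite[Theorem~18]{EHLS} and the remark following its proof, the data can be approximated by data which satisfy the dominant energy condition, are vacuum outside a compact set, and have harmonic asymptotics. The metrics converge uniformly, and $(E,P)$ converges. The corrections used there solve elliptic systems whose coefficients and right hand sides converge smoothly on compact sets, so the data converge smoothly on $\Omega$.

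Harmonic asymptotics satisfy the parity conditions of the gluing theorem of Corvino and Schoen \cite{CS}, see also \cite{CD}. By that theorem we can alter the vacuum end outside an arbitrarily large ball, keeping it vacuum, so that near infinity it is a boosted slice of a Kerr spacetime. This changes $(E,P)$, and the metric in the uniform norm, arbitrarily little. So we may assume that the end of $M$ is the hypersurface $t=\mathbf b\cdot x$, with $|\mathbf b|<1$, in a Kerr spacetime of mass $m$. Here $(t,x)$ are Cartesian Boyer--Lindquist coordinates.

Let $\chi_0$ decrease from $1$ on $(-\infty,0]$ to $0$ near $+\infty$, with $|\chi_0'|\leq(1-|\mathbf b|)/2$. Replace the end by the hypersurface
\[
t=\chi_0\big(\log(|x|/R_1)\big)\,\mathbf b\cdot x.
\]
Its slope is at most $(1+|\mathbf b|)/2$. Hence there is $R_0$ such that for all $R_1>R_0$ it is spacelike, and its metric $g_1$ is uniformly equivalent to $\delta$ on $\{|x|\geq R_0\}$, with constants independent of $R_1$. The new data agree with the old ones for $|x|\leq R_1$. Near infinity they are those of the maximal slice $t=0$, which has energy $m$ and satisfies \eqref{eqAsymp}.

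Let $Z\supset\Omega$ be a bounded set with $g_1$-perimeter at most $\cA(\Omega,g)$. By the isoperimetric inequality in the exterior of a Euclidean ball, the volume of $Z\cap\{|x|>R_0\}$ is bounded independently of $R_1$. So $Z$ meets some sphere $|x|=R\in(R_0,R_1)$ in area at most $C/(R_1-R_0)$. Discarding the part of $Z$ outside this sphere, we see that $\cA(\Omega,g_1)\geq\cA(\Omega,g)-C/(R_1-R_0)$. We take $R_1$ large, and apply Lemma~\ref{lemStrict} once more with $\eta$ small. This preserves \eqref{eqAsymp}.
\end{proof}

\section{Jang graphs of small energy}\label{secJang}

Let $(M,g,K)$ be asymptotically Euclidean and satisfy \eqref{eqAsymp}, with energy $E>0$. For the moment we impose no energy condition. For a function $f$ we write
\begin{gather*}
W=(1+|\nabla f|^2)^{1/2},\qquad w=W^{-1}\nabla f,\qquad h=W^{-1}\nabla^2f,\qquad\gbar=g+df^2,\\
\beta=h+K,\qquad q=\beta(w,\cdot)=d\log W+K(w,\cdot),\\
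\varrho=\mu+J(w),\qquad D^2=|\beta|_{\gbar}^2+|q|_{\gbar}^2.
\end{gather*}
The Jang equation is $\tr^{\gbar}\beta=0$. We use three results of Schoen and Yau \cite{SY}, see also \cite{E09,E13}.
\begin{enumerate}[(J1)]
\item There is a solution $f$ on a connected open set $M_0\subset M$ containing the end. Its graph $\Sigma$ is closed in $M\times\bR$. The manifold $(\Sigma,\gbar)$ has one asymptotically Euclidean end, of energy $E$, on which $f\to0$, $q=O(r^{-3})$ and $\scal^{\gbar}=O(r^{-4})$. It has finitely many other ends. On these $|f|\to\infty$, and $\Sigma$ converges smoothly to vertical cylinders over closed surfaces.
\item Over the interior of a ball on which the data are bounded in a sufficiently high $C^l$ norm, $\Sigma$ is a uniformly $C^{3,\alpha}$ hypersurface of $M\times\bR$, and $|d\log W|_{\gbar}$ is uniformly bounded. Consequently, local limits of vertical translates of such graphs are graphs or vertical cylinders.
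\item $\scal^{\gbar}=2\varrho+|\beta|_{\gbar}^2+2|q|_{\gbar}^2-2\divg^{\gbar}q$.
\end{enumerate}
We identify $\Sigma$ with $M_0$. Integrals and gradients on $\Sigma$ refer to $\gbar$. A \emph{test function} is a Lipschitz function on $\Sigma$ which vanishes where $|f|$ is large, and on the asymptotically Euclidean end equals a constant plus $O(r^{-1})$, with gradient $O(r^{-2})$. By (J3) and the inequality $4\varphi\langle q,\nabla\varphi\rangle\geq-\varphi^2|q|^2-4|\nabla\varphi|^2$, test functions satisfy
\begin{equation}\label{eqSY}
\cE(\varphi):=\int_\Sigma8|\nabla\varphi|^2+\scal^{\gbar}\varphi^2\geq\int_\Sigma4|\nabla\varphi|^2+(2\varrho+D^2)\varphi^2.
\end{equation}

The main estimate of this section is the following. It is stated for a general potential $V$, since it will be applied twice.

\begin{theorem}\label{thJang}
Suppose that there are a measurable function $V\geq0$ and constants $c,T_0>0$ such that
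\begin{equation}\label{eqCoercive}
\cE(\varphi)\geq\int_\Sigma\big(2|\nabla\varphi|^2+V\varphi^2\big)+c\int_{\{|f|\geq T_0\}}\varphi^2
\end{equation}
for all test functions. Then there is an open set $U\subset M_0$, with $M\setminus U$ compact and $\partial U$ smooth, and there are $1$-forms $\zeta^1,\zeta^2,\zeta^3$ on $U$ whose Gram matrix with respect to $\gbar$ has eigenvalues in $[\frac12,2]$, such that
\[
|\partial U|_g\leq CE^2,\qquad\int_U\Big(V+\sum_a|\nabla^{\gbar}\zeta^a|_{\gbar}^2\Big)\leq CE.
\]
The constant $C$ is absolute.
\end{theorem}

\begin{proof}
The first step is to cut off the cylindrical ends. Let $\Gamma$ be the cross-section of a limiting cylinder. Applying \eqref{eqCoercive} to functions which are independent of the height on a long piece far out, we get $\int_\Gamma6|\nabla\varphi|^2+\scal^\Gamma\varphi^2\geq c\int_\Gamma\varphi^2$ for all $\varphi$ on $\Gamma$. For large $T$ put $\Sigma_T=\{|f|\leq3T\}$ and
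\[
\cE_T(\varphi)=\int_{\Sigma_T}\big(8|\nabla\varphi|^2+\scal^{\gbar}\varphi^2\big)+2\int_{\partial\Sigma_T}H\varphi^2,
\]
where $H$ is the outward mean curvature of $\partial\Sigma_T$. As $T\to\infty$ we have $H\to0$, and the region $\{T\leq|f|\leq3T\}$ becomes a product. Separating variables and using the trace inequality, we find that $\cE_T(\varphi)\geq\int|\nabla\varphi|^2+\frac c2\varphi^2$ for all $\varphi$ supported in this region, with no boundary condition on $\partial\Sigma_T$.

Choose functions $\xi_1,\xi_2$ of $|f|$ with $\xi_1^2+\xi_2^2=1$ and $|\nabla\xi_i|\leq C/T$, where $\xi_1=1$ for $|f|\leq T$ and $\xi_1=0$ for $|f|\geq2T$. Then
\[
\cE_T(\varphi)=\cE(\xi_1\varphi)+\cE_T(\xi_2\varphi)-8\int\big(|\nabla\xi_1|^2+|\nabla\xi_2|^2\big)\varphi^2.
\]
For large $T$ the last term is absorbed, and we obtain
\begin{equation}\label{eqCoerciveT}
\cE_T(\varphi)\geq\int_{\Sigma_T}|\nabla\varphi|^2+\int_{\{|f|\leq T\}}V\varphi^2.
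\end{equation}
Increasing $T$, we can also find a smooth function $\theta$, equal to $0$ for $|f|\leq T/2$ and to $1$ for $|f|\geq T$, with $\int|\nabla\theta|^2\leq E$.

Next we make a conformal change. By \eqref{eqCoerciveT} there is a solution of
\[
-8\Delta^{\gbar}\psi+\scal^{\gbar}\psi=0\ \text{ in }\Sigma_T,\qquad4\partial_n\psi+H\psi=0\ \text{ on }\partial\Sigma_T,
\]
with $\psi\to1$ at infinity. Testing with its negative part and applying the strong maximum principle shows that $\psi>0$. The metric $\gtil=\psi^4\gbar$ is scalar-flat, has minimal boundary, and has energy $\tilde E=E-\frac1{16\pi}\cE_T(\psi)\leq E$.

Let $M_{\rm ext}$ be the exterior region of $(\Sigma_T,\gtil)$, that is, the region outside all compact minimal surfaces \cite[Lemma~4.1]{HI}. Let $x^1,x^2,x^3$ be the $\gtil$-harmonic functions on $M_{\rm ext}$ which satisfy Neumann conditions and are asymptotic to the coordinates. The inequality of Bray, Kazaras, Khuri, and Stern \cite{BKKS} states, in the scalar-flat case, that
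\begin{equation}\label{eqBKKS}
16\pi\tilde E\geq\int_{M_{\rm ext}}\frac{|\nabla^2x^a|^2}{|\nabla x^a|},
\end{equation}
where all terms refer to $\gtil$. In particular $\tilde E\geq0$, so $\cE_T(\psi)\leq16\pi E$.

Now we follow the idea of \cite{DongSong}. On $M_{\rm ext}$ set
\[
Q=\sum_{a,b}\big(\gtil(dx^a,dx^b)-\delta^{ab}\big)^2+(\psi-1)^2+\theta^2.
\]
Then $Q\to0$ at infinity. On $\partial M_{\rm ext}$ the three gradients are linearly dependent, so $Q\geq1$. Let $t_0=10^{-2}$. For $t\leq t_0$ let $U_t$ be the unbounded component of $\{Q<t\}$, and let $\alpha(t)$ be the $\gbar$-area of $\partial U_t$. On $U_{t_0}$ we have $|f|<T$, the metrics $\gbar$ and $\gtil$ are comparable, and the forms $\zeta^a=dx^a$ have the required Gram matrix. By \eqref{eqCoerciveT} and \eqref{eqBKKS},
\[
\int_{U_{t_0}}\Big(V+|\nabla Q|^2+\sum_a|\nabla^{\gbar}\zeta^a|^2\Big)\leq CE.
\]

Let $s<t<t_0$ be regular values of $Q$. The map $(x^1,x^2,x^3)$ is a local diffeomorphism with bounded distortion on $U_{t_0}$. The number of preimages in $U_t\setminus U_s$ is therefore a compactly supported integer-valued function on $\bR^3$, of total variation at most $C(\alpha(s)+\alpha(t))$. The Sobolev inequality gives $\vol(U_t\setminus U_s)\leq C(\alpha(s)+\alpha(t))^{3/2}$. By the coarea formula and the Cauchy--Schwarz inequality,
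\[
\int_s^t\alpha\leq\int_{U_t\setminus U_s}|\nabla Q|\leq CE^{1/2}\big(\alpha(s)+\alpha(t)\big)^{3/4}.
\]
Thus $I(s)=\int_s^{t_0-s}\alpha$ satisfies $I\leq CE^{1/2}(-I')^{3/4}$ almost everywhere on $(0,t_0/2)$. Where $I>0$, this says that $(I^{-1/3})'\geq C^{-1}E^{-2/3}$. Hence $I(t_0/4)\leq CE^2$, and there is a regular value $t$ with $\alpha(t)\leq CE^2$. Since $g\leq\gbar$, we may take $U=U_t$.
\end{proof}

From now on, $\Omega$ has extensions whose masses tend to zero and for which $\cA(\Omega,\cdot)$ is bounded below by a positive constant. This is the case if $m_B(\Omega)=0$. By Theorem~\ref{thRest} there are data $(M_j,g_j,K_j)$ which satisfy \eqref{eqAsymp} and $\mu_j>|J_j|$, such that
\[
E_j\to0,\qquad\inf_j\cA(\Omega,g_j)>0,\qquad(g_j,K_j)\to(g,K)\ \text{ smoothly on }\Omega.
\]

\begin{lemma}\label{lemVolume}
If $Z_j\subset M_j$ are bounded sets whose perimeters tend to zero, then $\vol(Z_j\cap\Omega)\to0$.
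\end{lemma}

\begin{proof}
Otherwise, by the relative isoperimetric inequality in $\Omega$, we have $\vol(\Omega\setminus Z_j)\to0$ along a subsequence. The characteristic functions of $\Omega\setminus Z_j$ then tend to zero in $BV(\Omega)$, so their traces tend to zero in $L^1(\partial\Omega)$. Hence the perimeter of $Z_j\cup\Omega$ tends to zero. This contradicts the lower bound for $\cA(\Omega,g_j)$.
\end{proof}

\begin{proposition}\label{propDirection}
The data on $\Omega$ have a parallel direction $w$ with $\mu+J(w)=0$. If $|w|<1$, then $\Rhat=0$.
\end{proposition}

\begin{proof}
Consider the Jang graphs of $(M_j,g_j,K_j)$. We have $\varrho_j\geq\mu_j-|J_j|>0$, and the cylindrical ends lie over a compact set. So \eqref{eqSY} gives \eqref{eqCoercive} with $V=\varrho_j+D_j^2$. Let $U_j$ be given by Theorem~\ref{thJang}. By Lemma~\ref{lemVolume}, $\vol(\Omega\setminus U_j)\to0$.

On each graph, differentiation of $w$ gives
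\begin{equation}\label{eqW}
\nabla_iw_l+K_{il}-K_{ik}w^kw_l=\beta_{ik}(\delta^k_l-w^kw_l).
\end{equation}
The point is that the right hand side is controlled however steep the graph is. Take a $g$-orthonormal basis with $w=|w|e_3$, and let $a,b\in\{1,2\}$. Then
\[
|\beta|_{\gbar}^2=\sum\beta_{ab}^2+2W^{-2}\sum\beta_{3a}^2+W^{-4}\beta_{33}^2,\qquad|q|_{\gbar}^2\geq|w|^2\sum\beta_{3a}^2.
\]
Since $W^{-2}+|w|^2=1$, we get $\sum\beta_{3a}^2\leq D^2$. The endomorphism $\delta-w\otimes w$ fixes $e_a$ and multiplies $e_3$ by $W^{-2}$. So the square of the $g$-norm of the right hand side of \eqref{eqW} is at most $2D^2$.

The volume element of $g_j$ is at most that of $\gbar_j$. It follows that the right hand side of \eqref{eqW} tends to zero in $L^2(U_j\cap\Omega,g)$. Extend $w_j$ by zero outside $U_j$. This adds to its derivative a measure of mass at most $C|\partial U_j|\to0$. Hence $w_j$ is bounded in $BV(\Omega)$, and a subsequence converges almost everywhere to a distributional solution $w$ of \eqref{eqParallel} with $|w|\leq1$. The equation shows that $w$ is Lipschitz, and then that it is smooth. From $\int_{U_j}\varrho_j\to0$ we get $\mu+J(w)=0$.

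Suppose that $|w|<1$. By \eqref{eqDomega} we have $\sup_\Omega|w|<1$. Choose a cut-off function $\xi$ on $[0,1]$ which equals $1$ near the range of $|w|^2$ and vanishes near $1$. On each graph, a $1$-form $\zeta$ satisfies
\[
\nabla\zeta+\zeta(w)K=\nabla^{\gbar}\zeta+\zeta(w)\beta.
\]
Consider the forms $\xi(|w_j|^2)\zeta^a_j$, extended by zero outside $U_j$. On their supports $g_j$ and $\gbar_j$ are uniformly comparable. So these forms are bounded, and there the right hand side above tends to zero in $L^2$. The derivative of $\xi(|w_j|^2)$ tends to zero in $L^1(U_j\cap\Omega)$, since $\nabla w_j$ is bounded in $L^2(U_j\cap\Omega)$ and $\xi'(|w_j|^2)\to0$ almost everywhere. As before, a subsequence converges to smooth forms $z^a$ with $\nabla z^a=-z^a(w)K$. They are linearly independent by the bound on the Gram matrices.

Together with \eqref{eqParallel}, this equation shows that the sections $(z^a(w),(z^a)^\sharp)$ are $\nhat$-parallel. They are orthogonal to the timelike section $(1-|w|^2)^{-1/2}(1,w)$, which is also parallel. Hence $\Rhat=0$.
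\end{proof}

\section{Perturbation to strict inequality along a null direction}\label{secStrict}

It remains to treat the case when the parallel direction is a unit vector field $\nu$. The form $\omega=K(\cdot,\nu)$ need not be closed for algebraic reasons, as the vacuum spacetimes of Kerr and Goldberg \cite{KG} show. We keep the assumptions made before Lemma~\ref{lemVolume}, and prove the following.

\begin{theorem}\label{thClosed}
If the parallel direction of Proposition~\ref{propDirection} is a unit vector field $\nu$, then $d\omega=0$.
\end{theorem}

The strategy is that of \cite[Theorem~3.1]{DS}, localized as in \cite{CH,HL}. When $d\omega\neq0$, the linearization of $\mu+J(\nu)$ has no cokernel, so this quantity can be made positive by a compactly supported perturbation. The perturbed data may violate the dominant energy condition in other directions. We show that this does no harm, since a Jang graph can point in those directions only at a definite cost.

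Suppose that $d\omega\neq0$ at an interior point. Choose a small geodesic ball $\mathcal B$ around it, of radius $r_0$, such that $d\omega\neq0$ on the closed concentric ball $\mathcal B'\subset\operatorname{int}\Omega$ of radius $2r_0$.

\begin{lemma}\label{lemImprove}
There are a symmetric $2$-tensor $\kappa$ supported in $\overline{\mathcal B}$, a smooth function $\phi$ which is positive in $\mathcal B$ and zero elsewhere, and a constant $\theta_0>0$, with the following property. For small $s>0$ and large $j$, the densities $(\mu',J')$ of $(g_j,K_j+s\kappa)$ satisfy, for all vectors $w$ over $\overline{\mathcal B}$ with $|w|_{g_j}\leq1$,
\[
\mu'+J'(w)\geq\mu_j+J_j(w)+
\begin{cases}
s\phi/2&\text{if }|w-\nu|\leq\theta_0,\\
-Cs&\text{in any case.}
\end{cases}
\]
\end{lemma}

\begin{proof}
For a vector field $X$ define $\kappa$ by
\[
\kappa-(\tr\kappa)g=\varpi:=X^\flat\otimes\nu^\flat+\nu^\flat\otimes X^\flat-\langle X,\nu\rangle\,\nu^\flat\otimes\nu^\flat,
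\]
so that $\varpi(\nu,\cdot)=X^\flat$. By \eqref{eqParallel}, the derivative of $\mu+J(\nu)$ at $(g,K)$ in the direction $(0,\kappa)$ is
\[
\phi:=(\divg\varpi)(\nu)-\langle K,\varpi\rangle=\divg X-\langle\varpi,\nabla\nu+K\rangle=\divg X-\omega(X).
\]
If $X^i=\nabla_lF^{li}-\omega_lF^{li}$ for a skew-symmetric tensor $F$, then $\phi=\frac12(d\omega)_{il}F^{il}$. Since $d\omega\neq0$, we can thus realize any function in $C_c^\infty(\mathcal B)$ as $\phi$, with $X$ compactly supported in $\mathcal B$.

Let $d$ be the distance to $\partial\mathcal B$. Start with a smooth vector field supported in $\overline{\mathcal B}$ which equals $e^{-1/d}\nabla d$ near the boundary. There $\phi=d^{-2}e^{-1/d}(1+O(d^2))$ and $|X|+|\nabla X|\leq Cd^{-2}e^{-1/d}$. Adding a compactly supported field of the above kind, we make $\phi$ positive on all of $\mathcal B$. Then $|\kappa|+|\nabla\kappa|\leq C\phi$. Finally, $(\mu'+J'(w))-(\mu_j+J_j(w))$ differs from $s\phi$ by at most
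\[
Cs\big(|w-\nu|+s+o(1)\big)\big(|\kappa|+|\nabla\kappa|\big)
\]
as $j\to\infty$. The lemma follows.
\end{proof}

\begin{lemma}\label{lemCost}
There are constants $c_1,r_1>0$ and a smooth neighborhood of $(g,K)$ on $\mathcal B'$ with the following property. Let $\Sigma$ be a Jang graph, as in {\rm(J1)}, of data in this neighborhood. If $z\in\Sigma$ lies over $\overline{\mathcal B}$ and $|w(z)-\nu|\geq\theta_0$, then the integral of $|\varrho|+D^2$ over the geodesic ball of radius $r_1$ around $z$ in $\Sigma$ is at least $c_1$.
\end{lemma}

\begin{proof}
Choose $r_1$ so small that (J2) applies to balls of radius $3r_1$. Suppose that the claim fails for a sequence of data converging to $(g,K)$. After vertical translations, the balls converge to a hypersurface through a point $(p,0)$, with $p\in\overline{\mathcal B}$. On it $\beta$, $q$ and $\varrho$ vanish, and $w(p)\neq\nu(p)$. We show that $d\omega(p)=0$, which is a contradiction.

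Suppose first that the limit is a graph. By \eqref{eqW}, $w$ is a parallel direction near $p$ with $|w|<1$, so there is a parallel timelike section. It is annihilated by $\Rhat$ and is not orthogonal to $(1,\nu)$. As $\Rhat(Y,Z)$ is skew-symmetric, \eqref{eqDomega} gives $d\omega=0$.

Otherwise the limit is a cylinder over a surface $\Gamma$ with unit normal $\nu'=w$. From $\beta=0$ we get $\nhat(1,\nu')=\omega'\otimes(1,\nu')$ along $\Gamma$, where $\omega'=K(\cdot,\nu')|_\Gamma$. The form $\omega'$ is closed, since $q=d\log W+K(w,\cdot)$ tends to zero in $L^2$. Passing to the limit in (J3) in the sense of distributions shows that $\Gamma$ is flat. Along $\Gamma$, the connection induced by $\nhat$ on $(1,\nu')^\perp/(1,\nu')$ is the Levi-Civita connection of $\Gamma$. Hence $\Rhat$, evaluated on the tangent plane of $\Gamma$, annihilates $(1,\nu')$ and acts trivially on this quotient. That is, it is a null rotation about $(1,\nu')$.

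The rest is algebra at $p$. From $\mu+J(\nu)=\mu+J(\nu')=0$, $\nu\neq\nu'$ and $\mu\geq|J|$ we get $\mu=0$ and $J=0$. Identify $\mathfrak{so}(1,3)$ with $T_pM\otimes\mathbb C$, where real vectors generate rotations and imaginary vectors generate boosts, and extend the scalar product bilinearly. By the constraint equations, $\Rhat(*Y)=\cW Y$ for a complex symmetric trace-free matrix $\cW$, the Weyl tensor.

The null rotations about $(1,\nu)$ are the complex multiples of a null vector $\mathbf m=e_1+ie_2$, for a suitably oriented orthonormal basis of $\nu^\perp$. The stabilizer of the line through $(1,\nu)$ is $\mathbf m^\perp=\operatorname{span}_{\mathbb C}\{\mathbf m,\nu\}$. By \eqref{eqDomega} the image of $\cW$ lies in $\mathbf m^\perp$. As $\cW$ is symmetric and trace-free,
\[
\cW=a\,\mathbf m\otimes\mathbf m+b\,(\mathbf m\otimes\nu+\nu\otimes\mathbf m)
\]
for some $a,b\in\mathbb C$. If $b=0$, then all values of $\Rhat$ are null rotations about $(1,\nu)$, and $d\omega(p)=0$.

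Now $\cW\nu'$ is a null rotation about $(1,\nu')$ which preserves the different null line through $(1,\nu)$. So it vanishes:
\[
\big(a\,\mathbf m\cdot\nu'+b\,\nu\cdot\nu'\big)\mathbf m+b\,(\mathbf m\cdot\nu')\,\nu=0.
\]
If $\mathbf m\cdot\nu'\neq0$, the coefficient of $\nu$ gives $b=0$. If $\mathbf m\cdot\nu'=0$, then $\nu'=-\nu$, and the coefficient of $\mathbf m$ gives $b=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thClosed}]
Let $s>0$ be small and $j$ large. Consider the Jang graph $\Sigma$ of $(M_j,g_j,K_j+s\kappa)$. These data satisfy \eqref{eqAsymp} and have energy $E_j$. Let $\mathcal N\subset\Sigma$ be the set of points over $\overline{\mathcal B}$ where $|w-\nu|>\theta_0$. By Lemma~\ref{lemImprove},
\begin{equation}\label{eqRho}
\varrho\geq-Cs\ \text{ on }\mathcal N,\qquad\varrho\geq\mu_j-|J_j|+\tfrac12s\phi>0\ \text{ outside }\mathcal N.
\end{equation}
For a test function $\varphi$ put $\mathcal D(\varphi)=\int_\Sigma|\nabla\varphi|^2+(|\varrho|+D^2)\varphi^2$.

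By (J2), we can cover $\mathcal N$ by geodesic balls of radius $r_1$ centered in $\mathcal N$ which have uniformly bounded geometry and bounded overlap. On each of them $|\varrho|+D^2$ is uniformly bounded, and by Lemma~\ref{lemCost} its integral is at least $c_1$. The Poincar\'e inequality on these balls gives
\begin{equation}\label{eqPoincare}
\int_{\mathcal N}\varphi^2\leq C\,\mathcal D(\varphi),
\end{equation}
with $C$ independent of $s$ and $j$. By \eqref{eqSY}, \eqref{eqRho} and \eqref{eqPoincare}, we can fix $s>0$ so small that for all large $j$
\[
\cE(\varphi)\geq3\int_\Sigma|\nabla\varphi|^2+\mathcal D(\varphi)-Cs\int_{\mathcal N}\varphi^2\geq3\int_\Sigma|\nabla\varphi|^2+\tfrac12\mathcal D(\varphi).
\]

Let $\mathcal B_0$ be the ball concentric with $\mathcal B$ of half the radius. Using \eqref{eqPoincare} on $\mathcal N$ and \eqref{eqRho} outside it, we find
\[
\int_{\Sigma\cap(\mathcal B_0\times\bR)}\varphi^2\leq C'\mathcal D(\varphi),\qquad\int_{\{|f|\geq1\}}\varphi^2\leq C_j\mathcal D(\varphi),
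\]
where $C'$ does not depend on $j$. Thus \eqref{eqCoercive} holds with $V$ equal to $(4C')^{-1}$ times the characteristic function of $\mathcal B_0$. Theorem~\ref{thJang} gives sets $U_j$ with $|\partial U_j|\to0$ and $\vol(\mathcal B_0\cap U_j)\to0$. On the other hand, $\vol(\mathcal B_0\setminus U_j)\to0$ by Lemma~\ref{lemVolume}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thMain}]
Part (i) is contained in Theorem~\ref{thWaves}. For (ii), admissible extensions satisfy $\cA(\Omega,g)=|\partial\Omega|>0$, so Proposition~\ref{propDirection} gives a parallel direction $w$ with $\mu+J(w)=0$. If $|w|<1$, then $\Rhat=0$ and $\Omega$ is locally contained in Minkowski spacetime. If $|w|=1$, then $d\omega=0$ by Theorem~\ref{thClosed}, and Lemma~\ref{lemPP} applies.
\end{proof}

\section{Concluding remarks}\label{secRemarks}

\begin{remark}\label{remHorizons}
Several conditions excluding horizons are in use. The extensions of Theorem~\ref{thWaves} contain no closed minimal surface and no closed marginally outer trapped surface, for either choice of normal or of time orientation. Hence Theorem~\ref{thMain}(i), and with it the failure of strict positivity, also holds if any of these surfaces are forbidden, instead of or in addition to the outer-minimizing condition.

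The proof of (ii) uses admissibility only through a positive lower bound for $\cA(\Omega,g)$ which is independent of the extension. Such a bound also holds if closed minimal surfaces are forbidden. Indeed, the surface of least area enclosing a fixed ball in the interior of $\Omega$ must then touch the ball, and the monotonicity formula in $\Omega$ bounds its area from below. We do not prove (ii) for the definition in which only marginally outer trapped surfaces are forbidden.
\end{remark}

\begin{remark}
For a ball in a pp-wave with $\Rhat\neq0$ the infimum is not attained, since three-dimensional data with $E=|P|$ come from Minkowski spacetime \cite{BC,HZ}. Along the minimizing sequence of Section~\ref{secWaves} the energy tends to $E_0>0$, and the energy-momentum vector converges to a null vector.
\end{remark}

\begin{remark}
Like the theorem of Huisken and Ilmanen, Theorem~\ref{thMain} is a local characterization. We have not determined which large domains in pp-wave spacetimes have zero Bartnik mass.
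\end{remark}

\end{document}
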